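\documentclass[12pt,leqno]{article}
\usepackage{times,a4wide,amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{subsection}
\makeatletter
\newcommand{\para}{\@startsection{subsection}{2}{\z@}{-3ex}{-1.5ex}{\normalfont\bfseries}{}}
\makeatother

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fbar}{\overline{\FF}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
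\newcommand{\om}{\underline{\omega}}
\newcommand{\kb}{\bar\kappa}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ord}{ord}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Forms mod $p$ of weight one with fixed ramification\\
and large Galois image, for infinitely many $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $M\geq5$ be an integer and $p$ a prime not dividing~$M$. A cusp form
mod~$p$ of weight one and level~$M$, in the sense of Katz, is a section of
$\om(-\mathrm{cusps})$ on~$X_1(M)_{\Fbar_p}$. An eigenform of this kind has
a Galois representation
$$
\rho\colon G_\QQ\longrightarrow\GL_2(\Fbar_p)
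$$
that is unramified outside~$M$, and in particular at~$p$. We say that
$\rho$ has \emph{large image} if its projective image is
$\PSL_2(\FF_{p^d})$ or $\PGL_2(\FF_{p^d})$ for some~$d$. For $p\geq7$, a
form with large image does not lift to characteristic zero in weight one,
at any level.

Fix a finite set $S$ of primes. By the theorem of Hermite and Minkowski,
only finitely many irreducible non-dihedral representations
$G_\QQ\to\PGL_2(\CC)$ are unramified outside~$S$. At a fixed level, only
finitely many $p$ carry weight one forms with large image. One may
therefore ask whether $S$ alone bounds~$p$. The aim of this article is to
show that it does not. We prove in Theorem~\ref{main} that
\begin{quote}
\emph{for infinitely many primes $p$ there is a Galois extension of~$\QQ$,
unramified outside $\{2,73\}$, with group $\PSL_2(\FF_{p^d})$ or
$\PGL_2(\FF_{p^d})$ for some~$d$.}
\end{quote}
More precisely, for each $n\geq3$ there is an eigenform of weight one and
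level $4\cdot73^n$ with large image, in a characteristic $p$ such that
$p^{72}\equiv1$ modulo~$73^{n-1}$. It follows that the cyclotomic
$\ZZ_{73}$-extension of one number field has everywhere unramified
extensions with groups $\PSL_2(\FF_{p^d})$ for infinitely many~$p$.

The first weight one forms that lift at no level were found by Mestre, for
$p=2$; see the appendices by Mestre and Wiese to Edixhoven's
article~\cite{Ed}. Buzzard~\cite{Bu} found a $\PGL_2(\FF_{199})$-extension
unramified outside $\{2,41\}$. Schaeffer~\cite{Sch} found many more
examples, including a $\PGL_2(\FF_{74873})$-extension ramified only at~$7$.
All these come from computations at individual levels. The usual
constructions that work for infinitely many~$p$ start from a compatible
system, as in~\cite{Zy}, and have to allow ramification at~$p$. We know of
no earlier result giving infinitely many~$p$ for a fixed~$S$. For
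alternating and symmetric groups an analogous statement was conjectured by
Roberts and Venkatesh~\cite{RV}.

Our method is to compare integral structures. For a character $\kappa$ of
conductor~$\ell^n$, the primes modulo which there are weight one forms of a
certain type are the divisors of an ideal $\fa(\kappa)$ of a cyclotomic
field. In Section~\ref{sec2} we choose the type at~$2$ so that all these
forms have large image. In Section~\ref{sec3} we construct an integral
structure at~$\ell$ on which $U_\ell$ is invertible, and in
Section~\ref{sec4} we use this invertibility to determine it at the
supersingular points. Section~\ref{sec5} deduces how the ideal class of
$\fa(\kappa)$ varies with~$\kappa$. Section~\ref{sec6} shows that
$\fa(\kappa)$ is prime to~$\ell$ unless there are companion forms
mod~$\ell$. In Section~\ref{sec7} we take $\ell=73$ and find a character of
the class group that detects this variation, but kills any given prime
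other than those above~$73$ once $n$ is large.

Several ingredients are adapted from the work of others. Chinburg, Pappas
and Taylor~\cite{CPT} used Riemann--Roch to express classes of lattices of
weight two forms of prime level by a quadratic Stickelberger element.
Theorem~\ref{class} is a formula of that kind in weight one and with wild
ramification. The identities in Section~\ref{sec3} are variants of those of
Atkin and Li~\cite{AL}. Section~\ref{sec4} uses the contraction argument
familiar from Colmez's lattices $D^\natural\subset D^\sharp$ \cite{Co}, and
Artin--Schreier bases as in~\cite{VM}. Companion forms are those of Serre
and Gross~\cite{Gro}. The special role of the primes above~$\ell$ in class
groups of real $\ZZ_\ell$-extensions goes back to Greenberg~\cite{Gre}.

The method does not allow us to prescribe~$p$, and the last step depends on
numerical properties of~$73$. The computations that it needs are small and
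independent of~$n$, and we give the data for checking them.

\section{Forms of weight one with the multiplier of $\eta^{12}$}\label{sec2}
\para
Throughout, $\ell>13$ is a prime with $\ell\equiv1$ modulo~$12$, and
$n\geq3$. We put:
$$
e=\ell^{n-2},\qquad N=(\ell-1)e,\qquad s=(\ell-1)/12.
$$
Let $K\subset\CC$ be the field of $(\ell-1)\ell^{n-1}$th roots of unity, and
$O=O_K[1/(\ell-1)]$. The letter $\fl$ denotes a prime of $K$ above~$\ell$.
Its completion is $\QQ_\ell(\mu_{\ell^{n-1}})$, with residue field
$\FF_\ell$ and ramification index~$N$. For a character $\kappa$ of
$(\ZZ/\ell^n\ZZ)^*$ we define $a_\fl(\kappa)$ in $\ZZ/(\ell-1)\ZZ$ by:
$$
\kappa(d)\equiv d^{a_\fl(\kappa)}\pmod\fl.
$$
From now on $\kappa$ is odd and primitive. Then $\lambda=\kappa(1+\ell)-1$
is a uniformizer at every~$\fl$.

Let $X_\mu$ be the smooth curve over $O$ that classifies generalized
elliptic curves with an embedding of~$\mu_{\ell^n}$ (see \cite[\S9.3]{DI}).
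It is projective over~$O[1/\ell]$. The width $w_c$ of each cusp $c$ is odd,
so we can define:
$$
\cL=\om^{-5}\Bigl(\sum_c\tfrac{w_c-1}{2}\,c\Bigr).
$$
Multiplication by $\Delta$ gives
$\cL^2\cong\om^2(-\mathrm{cusps})\cong\Omega^1$. We identify a section $h$
of $\cL$ with $\eta^{12}h$. This is a cusp form of weight one on
$\Gamma(2)\cap\Gamma_1(\ell^n)$ on which $\GL_2(\FF_2)\cong S_3$ acts by its
sign character~$\varepsilon$. Its expansion at $\infty$ is a series
$\sum_{m\text{ odd}}c_mQ^m$ in $Q=q^{1/2}$. Replacing $z$ by $2z$ makes it a
form of level~$4\ell^n$. The Hecke operators away from $2\ell$ and the
characteristic commute with $\GL_2(\FF_2)$, hence preserve these forms.

\begin{prop}\label{galois}
Let $\fp$ be a maximal ideal of $O[1/\ell]$, of residue characteristic~$p$,
and embed $O/\fp$ in~$\Fbar_p$. Let $f$ in $\rH^0(X_{\mu,\Fbar_p},\cL)$ be a
non-zero eigenform with character~$\kappa$. Then its Galois representation
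is unramified outside $2\ell$, has conductor~$4\ell^n$, and has large image.
Inertia at $2$ has image of order~$3$, and inertia at $\ell$ acts
by~$1\oplus\kappa$.
\end{prop}
\begin{proof}
Note that $p\nmid 6\ell(\ell-1)$. The representation $\rho$ of a Katz
eigenform of weight one is unramified at~$p$; see~\cite{Gro}, \cite{CV}
and, for the general statement,~\cite{Wi}.

The product of $f$ with a high power of the Hasse invariant lifts to
characteristic zero, with the same characters $\varepsilon$ and~$\kappa$. By
\cite[Lemme~6.11]{DS}, its eigenvalues are the reductions of those of an
eigenform with these characters. As $\varepsilon$ is the cuspidal
representation of $\GL_2(\FF_2)$, the local component of that eigenform at
$2$ is supercuspidal of depth zero. As $\kappa$ is primitive, the component
at $\ell$ is a principal series with one unramified character. By
local-global compatibility~\cite{Ca}, inertia at $\ell$ acts by
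$1\oplus\kappa$, and inertia at $2$ acts by the two characters of order~$3$,
which Frobenius interchanges. All these characters have order prime to~$p$.
So the same holds for~$\rho$, which is therefore irreducible, of
conductor~$4\ell^n$.

The projective image has an element of order~$\ell$, so it is not $A_4$,
$S_4$ or~$A_5$. If it were dihedral, both inertia groups, being cyclic of
order greater than two, would lie in its cyclic subgroup of index two. That
would give a quadratic field unramified at all primes. We conclude by
Dickson's classification.
\end{proof}

In particular, the $\kappa$-part of $\rH^0(X_{\mu,K},\cL)$ is zero. Indeed,
an eigenform in it would have a Galois representation with finite
image~\cite{DS}, and we could reduce it modulo a large prime not dividing
the order of that image. The same applies to~$\kb$, so by Serre duality the
$\kappa$-part of $\rH^1(X_{\mu,K},\cL)$ is zero too.

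\section{An integral structure on which $U_\ell$ is invertible}\label{sec3}
\para
For $\gamma=\mat abcd$ in $\GL_2(\ZZ[1/\ell])$ of positive determinant, put
$$
(g|\gamma)(z)=\varepsilon(\gamma\bmod2)\,(cz+d)^{-1}g(\gamma z).
$$
The meromorphic sections of $\cL_\CC$ with character $\kappa$ are the $g$,
meromorphic also at the cusps, with $g|\gamma=\kappa(d)g$ for $\gamma$
in~$\Gamma_0(\ell^n)$. With $w=\mat0{-1}{\ell^n}0$ we define:
$$
Ug=\sum_{j\bmod\ell}g|\mat1j0\ell,\qquad Vg=g(\ell z),\qquad Wg=g|w.
$$
The operator $W$ interchanges the characters $\kappa$ and~$\kb$. If
$g=\sum c_mQ^m$ is weakly holomorphic, that is, has poles only at cusps,
then $Ug=\sum c_{\ell m}Q^m$. We write $g\otimes\kb=\sum\kb(m)c_mQ^m$.

Multiplying out the matrices, we find:
$$
UWUg=\frac1\ell\sum_{j,k\bmod\ell}
g\,\Big|\mat{1-jk\ell^{n-1}}{j^2k\ell^{n-2}}{-k\ell^n}{1+jk\ell^{n-1}}
\mat1{j/\ell}01w.
$$
For $j\neq0$ the sum over $k$ vanishes, because $\kappa$ is primitive.
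Hence $UWU=W$. As $W^2=-\ell^{-n}$, the operator $U$ is bijective, with
inverse~$W^{-1}UW$.

Next, $WU^ng$ is the sum over $j$ modulo $\ell^n$ of the
$g|\mat1j0{\ell^n}w$. The terms with $\ell\mid j$ add up to $VWU^{n-1}g$.
For the other~$j$, choose $u$ even and $b$ such that $ju+b\ell^n=-1$. Then
$\mat1j0{\ell^n}w=\mat jb{\ell^n}{-u}\mat{\ell^n}u0{\ell^n}$, and the term
is $\ell^{-n}\kappa(-u)g(z+u/\ell^n)$. For weakly holomorphic~$g$ these
terms add up to $c_\kappa\cdot g\otimes\kb$, where
$c_\kappa=\ell^{-n}\kappa(-2)\tau(\kappa)$ and $\tau(\kappa)$ is the Gauss
sum. We define $\Psi=c_\kappa^{-1}WU^{n-1}$. As
$c_\kappa c_{\kb}=-\ell^{-n}$, we have shown:
\begin{equation}\label{psi}
\Psi Ug=g\otimes\kb+V\Psi g,\qquad \Psi^2=1,\qquad U^{-1}=\Psi U\Psi.
\end{equation}

Let $h$ be a modular function on $\Gamma_0(\ell)$ with an even
character~$\nu$. We write $h*g=h(\ell^{n-1}z)g(z)$ and
$h^w=h(-1/\ell z)$. Then $U^{n-1}(h*g)=hU^{n-1}g$, and so:
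\begin{equation}\label{semilinear}
\Psi(h*g)=(c_\kappa/c_{\kappa\nu})\cdot h^w*\Psi g.
\end{equation}
The factor $c_\kappa/c_{\kappa\nu}$ is a root of unity. To see this, average
the two Gauss sums over the subgroup $1+\ell^{n-1}\ZZ$: both reduce to sums
over one and the same residue class modulo~$\ell$, on which $\nu$ is
constant.

\para
Let $\cA(\kappa)$ be the space of rational sections of $\cL$ on $X_{\mu,K}$
with character~$\kappa$. It is a line over $K(X_0(\ell^n))$. The weakly
holomorphic forms with coefficients in $K$ are a $K$-structure on those
over~$\CC$, so $U$ is bijective on them. For such a form, \eqref{psi} gives
$\Psi g=\sum_{m\geq0}V^m((U^{-m-1}g)\otimes\kb)$, coefficient by
coefficient, so $\Psi g$ has coefficients in~$K$. Each element of
$\cA(\kappa)$ is the quotient of such a form by a polynomial
in~$j(\ell^nz)$. Hence $U$ is a bijection of $\cA(\kappa)$, and $\Psi$ is a
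bijection from $\cA(\kappa)$ to~$\cA(\kb)$.

For weakly holomorphic $g$, let $v_\fl(g)$ be the minimum of the valuations
of its coefficients, with $v_\fl(\lambda)=1$. We extend $v_\fl$ to
quotients. In this way $\cA(\kappa)$ embeds in the completion of
$K\otimes_{O_K}O_K((Q))$ for~$v_\fl$, which is a field. There $U$ is still
given by its formula on coefficients, and \eqref{psi} still holds, because
each of the three terms in its first identity is linear
over~$K(j(\ell^nz))$.

\para\label{sheaf}
Let $X=X_0(\ell)_O$. It is normal, and smooth away from~$\ell$. Its fibre at
$\fl$ consists of two $j$-lines $C_\fl$ and~$C'_\fl$, containing the cusps
$\infty$ and~$0$, which cross at the $s$ geometric supersingular points.
These points have no automorphisms other than~$\pm1$, so the local equation
there is $xy=\ell$ (see \cite[VI.6.9]{DR}). On $K(X)$, the valuations of
$C_\fl$ and $C'_\fl$ are $v_\fl(h)$ and~$v_\fl(h^w)$.

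The product $*$ makes $\cA(\kappa)$ a $K(X)$-vector space of
dimension~$\ell^{n-1}$. It corresponds to the morphism
$\pi\colon X_\mu\to X$ given by $z\mapsto\ell^{n-1}z$. For $v_\fl$, the
residue extension of $K(X_0(\ell^n))$ over $\pi^*K(X)$ is
$\FF_\ell(j)/\FF_\ell(j^{\ell^{n-1}})$, which has the full
degree~$\ell^{n-1}$. So the condition $v_\fl(g)\geq i$ defines a finitely
generated lattice in $\cA(\kappa)$ over the local ring of $X$
along~$C_\fl$. By \eqref{semilinear}, the condition $v_\fl(\Psi g)\geq0$
defines a lattice over the local ring along~$C'_\fl$.

For a family of integers $i=(i_\fl)$, let $\cW(\kappa,i)$ be the reflexive
coherent sheaf on $X$ that is the $\kappa$-part of $\pi_*\cL$
over~$O[1/\ell]$, and that is given along $C_\fl$ and $C'_\fl$ by:
$$
v_\fl(g)\geq i_\fl,\qquad v_\fl(\Psi g)\geq0.
$$
We write $\cW(\kappa)$ for $\cW(\kappa,0)$. By Section~\ref{sec2},
$\rH^0(X,\cW(\kappa))$ is zero and $\rH^1(X,\cW(\kappa))$ is finite. We let
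$\fa(\kappa)\subset O$ be the Fitting ideal of the latter. For a maximal
ideal $\fp$ of~$O$, the long exact sequence gives:
\begin{equation}\label{divides}
\fp\mid\fa(\kappa)\quad\Longleftrightarrow\quad
\rH^0(X,\cW(\kappa)/\fp\cW(\kappa))\neq0.
\end{equation}
For $\fp\nmid\ell$, this means that Proposition~\ref{galois} applies to
some~$f$.

\para
Fix~$\fl$, and write $v=v_\fl$. Let $R$ be the semi-local ring of $X$ at the
nodes above~$\fl$, and for $i$ in $\ZZ$ let $\Lambda(\kappa,i)$ be the
$R$-module given by our sheaf with $i_\fl=i$. It consists of the $g$ in
$\cA(\kappa)$ with $v(g)\geq i$ and $v(\Psi g)\geq0$ that have no pole at
any point with supersingular reduction at a place above~$\fl$. The condition
on poles is preserved by $U$, $U^{-1}$ and~$\Psi$, since supersingularity is
invariant under isogeny.

Write $g=g'+VUg$, where $g'$ is the part of $g$ with exponents prime
to~$\ell$. Then $v(g\otimes\kb)=v(g')$, so by~\eqref{psi}:
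$$
\min\bigl(v(Ug),v(\Psi Ug)\bigr)=\min\bigl(v(Ug),v(g'),v(\Psi g)\bigr)
=\min\bigl(v(g),v(\Psi g)\bigr).
$$
Together with $\Psi^2=1$, this proves the following.

\begin{prop}\label{stable}
We have $U\Lambda(\kappa,0)=\Lambda(\kappa,0)$ and
$\Psi\Lambda(\kappa,0)=\Lambda(\kb,0)$.
\end{prop}

\section{The integral structure at the supersingular points}\label{sec4}
\para\label{igusa}
We recall what we need about Igusa curves from \cite[Ch.~12]{KM}. The fibre
of $X_\mu$ at $\fl$ is the Igusa curve of level~$\ell^n$, minus its
supersingular points. Its function field $\cK\subset\FF_\ell((q))$ is Galois
over $\FF_\ell(j)$, with group $(\ZZ/\ell^n\ZZ)^*/\{\pm1\}$. On this fibre
$\om$ is trivialized by a root of the Hasse invariant with
$q$-expansion~$1$. Thus the $q$-expansion modulo $\ell$ of an
$\fl$-integral form of weight $k$ and character $\kappa$ lies in
$\cK\otimes(O/\fl^N)$, and $d$ acts on it by~$d^k\kappa(d)$. We say that an
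element on which all $d$ act by $d^k$ has \emph{weight}~$k$. We extend the
action to $\cK(\eta^{12})=\cK(\sqrt{j-1728})$ by giving $\eta^{12}$
weight~$6$. This quadratic extension of $\cK$ is ramified only at the cusps.

Over the completion of the moduli stack at a geometric supersingular point,
the Igusa curves give a totally ramified tower of local fields
$L_0\subset L_1\subset\dots\subset L_n$, with
$\Gal(L_k/L_0)=(\ZZ/\ell^k\ZZ)^*$. Let $\ord$ be the valuation, normalized
by $\ord(L_1^*)=\ZZ$. Then:
\begin{enumerate}
\item[(a)] a non-zero element of weight $k$ lies in~$L_1$, and its order is
$-k$ modulo~$\ell-1$;
\item[(b)] $dq/q$ is a differential on $L_1$ of weight $-2$ and
order~$\ell$;
\item[(c)] for $1\leq k<n$, the extension $L_{k+1}/L_k$ has ramification
break~$\ell^{2k}-1$.
\end{enumerate}
Here (a) holds because the root of the Hasse invariant has a simple zero,
(b) then follows from the Kodaira--Spencer isomorphism, and (c) is
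in~\cite[\S12.9]{KM}.

Since $xy=\ell$ at the nodes, $NC_\fl$ and $NC'_\fl$ are Cartier divisors.
We put $\cI_\fl=\cO_X(-NC_\fl)$. Our first step is to compare the sheaves
for different characters.

\begin{prop}\label{twist}
Let $\nu$ be a character of $\FF_\ell^*/\mu_{12}$, and for each $\fl$ let
$b_\fl\in12\ZZ$ represent~$a_\fl(\nu)$. Let $\cH$ be the sheaf on $X$ of
modular functions $h$ with character $\nu$ that are regular away from~$\ell$
and satisfy $v_\fl(h)\geq b_\fl e$ and $v_\fl(h^w)\geq0$ along $C_\fl$
and~$C'_\fl$. Then $\cH$ is invertible, and:
$$
\cH^s\cong\bigotimes_\fl\cI_\fl^{b_\fl/12},\qquad
\cW(\kappa\nu,i+be)\cong\cW(\kappa,i)\otimes\cH.
$$
At a node above~$\fl$, a generator of $\cH$ has the form
$\lambda^{b_\fl e}h$, where $v_\fl(h)=0$ and the reduction $\bar h$ has
order~$-b_\fl$.
\end{prop}
\begin{proof}
The cover $X_1(\ell)/\mu_{12}\to X_0(\ell)$ is \'etale of degree $s$ away
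from~$\ell$ (see \cite[II.2]{Ma}). This gives all claims over~$O[1/\ell]$.
At regular points of~$X$, a reflexive sheaf of rank one is invertible.

At a node, the local divisor class group is generated by~$C_\fl$. Hence
$\cH[1/\ell]$ has a local generator~$h$, which we scale so that
$v_\fl(h)=0$. Let $x$ be a local equation of~$NC'_\fl$; it restricts to a
uniformizer on~$C_\fl$. The divisor of $h^s$ is a Cartier multiple
of~$C'_\fl$, so $h^s$ is a unit times some~$x^m$. It follows that
$\ord\bar h=12m$ and $v_\fl(h^w)=12me$. By~(a), $12m\equiv-b_\fl$
modulo~$\ell-1$, and after multiplying $h$ by a power of $x$ we have
$12m=-b_\fl$. Then $\lambda^{b_\fl e}h$ generates $\cH$ in codimension one,
hence at the node. The two isomorphisms can be checked in codimension one,
where they follow from the definitions and~\eqref{semilinear}.
\end{proof}

\para
Fix $\fl$ again, and put $a=a_\fl(\kappa)$. Let $\cK(a)$ be the subspace of
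$\eta^{12}\cK$ on which the subgroup of order $\ell-1$ of
$(\ZZ/\ell^n\ZZ)^*$ acts by~$d^{a+1}$. Let $\gamma$ be the action of
$1+\ell$, and $T=\gamma-1$. By the normal basis theorem, $\cK(a)$ is free of
rank one over $\FF_\ell(j)[T]/(T^{\ell^{n-1}})$. We write $[T^m]$ for the
kernel of~$T^m$.

\begin{prop}\label{poles}
For every $i$ in~$\ZZ$, the map $g\mapsto\lambda^{-i}g\bmod\fl$ identifies
the quotient $\Lambda(\kappa,i)/\Lambda(\kappa,i+1)$ with
$$
\{x\in\cK(a)[T]\;|\;\ord x\geq-\ell(i+1)\text{ at all supersingular points}\}.
$$
\end{prop}
\begin{proof}
With $h$ as in Proposition~\ref{twist} and $b=b_\fl$, the function
$h(\ell^{n-1}z)$ reduces to $\bar h^{\ell^{n-1}}$, which has
order~$-\ell be$. So the statements for $(\kappa,i)$ and $(\kappa\nu,i+be)$
are equivalent. Here $b$ can be any multiple of~$12$, and $\ell-1>12$. We
may therefore assume that $a\neq1$ and $0\leq i<N$. Put $m=i+1$
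and $r=\ell^{n-1}-m$.

We have $O/\fl^m=\FF_\ell[\lambda]/(\lambda^m)$. If $v(g)\geq0$, write the
reduction of $g$ modulo $\fl^m$ as $\sum_{k<m}x_k\lambda^k$, with the $x_k$
in~$\cK(a)$. As $\gamma$ acts on it by $1+\lambda$, we have $Tx_0=0$ and
$Tx_k=x_{k-1}$. So $g\mapsto x_{m-1}$ gives an injection
$$
\{g\;|\;v(g)\geq0\}/\{g\;|\;v(g)\geq m\}\longrightarrow
\cK(a)[T^m]=T^r\cK(a)
$$
that commutes with~$U$. It is bijective, as both sides have dimension
$m\ell^{n-1}$ over $\FF_\ell(j^{\ell^{n-1}})$. Let $\cM$ be the image
of~$\Lambda(\kappa,0)$. The image of $\Lambda(\kappa,i)$ is~$\cM[T]$, and
this is what we must determine.

Let $\cD$ be the set of $x$ in $\cK(a)$ such that $x\,dq/q$ is regular at
the supersingular points of the curve with function field~$\cK(\eta^{12})$.
We claim that
\begin{equation}\label{cartier}
\cM=T^r\cD.
\end{equation}
Both sides are finitely generated lattices in $T^r\cK(a)$ over the
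semi-local ring of $\FF_\ell[j^{\ell^{n-1}}]$ at the supersingular points.
So there is a power $u$ of the supersingular polynomial such that
$T^r(u\cD)\subset\cM\subset T^r(u^{-1}\cD)$. Now $U$ acts on the $x\,dq/q$
as the Cartier operator. In a local parameter~$z$, this operator sends
$z^k\,dz/z$ to $z^{k/\ell}\,dz/z$ if $\ell\mid k$, and to zero otherwise.
Hence, for large~$t$, we have $U^t(u\cD)=\cD$, and the differentials given
by $U^t(u^{-1}\cD)$ have at most simple poles. By~(b), the subgroup of order
$\ell-1$ acts on these differentials by the non-trivial
character~$d^{a-1}$. It fixes the supersingular points, so the residues
vanish, and $U^t(u^{-1}\cD)=\cD$. As $U$ commutes with~$T$, and $U\cM=\cM$
by Proposition~\ref{stable}, we obtain~\eqref{cartier}.

The rest is a computation in the completion at a supersingular point. Let
$O_k$ be the ring of integers of~$L_k$, let $\Omega_k$ be its module of
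regular differentials, and let $\varpi$ be a uniformizer of~$L_1$. By~(c),
$L_{k+1}$ has an Artin--Schreier generator $y_k$ over $L_k$ with
$T^{\ell^{k-1}}y_k=1$ and $\ord y_k=-\ell^k+\ell^{-k}$. For
$0\leq t<\ell^{n-1}$, written $t=\sum t_k\ell^{k-1}$ in base~$\ell$, put
$y^{[t]}=\prod y_k^{t_k}$. Then
$$
\ord y^{[t]}=-\ell t+\sum_k t_k\ell^{-k}.
$$
The last sums lie in $[0,1)$ and are distinct. Hence the
$\varpi^{\ell t}y^{[t]}$ form an $O_1$-basis of~$O_n$. The operator
$T^{\ell^{k-1}}$ is $L_k$-linear, and acts on polynomials in $y_k$ as the
difference operator. Applying these operators in order of decreasing~$k$, we
see that $T^ty^{[t]}=\prod t_k!$, a non-zero constant. Therefore
$O_n[T^m]$ is spanned by the basis elements with $t<m$, and
\begin{equation}\label{graded}
T^{m-1}(O_n[T^m])=\varpi^{\ell(m-1)}O_1.
\end{equation}

The trace identifies $\Omega_n$ with $\mathrm{Hom}_{O_1}(O_n,\Omega_1)$, and
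the adjoint of $T$ is $T^*=\gamma^{-1}-1$. Let $\beta$ be a differential
on~$L_1$, and write $\beta=T^r\alpha$ with $\alpha$ a differential on~$L_n$.
The kernel of $T^r$ on differentials is the annihilator of
$T^{*r}L_n=L_n[T^m]$, and $O_n[T^m]$ is a direct summand of~$O_n$. So
$\beta$ is in $T^r\Omega_n$ if and only if $\mathrm{Tr}(z\alpha)$ is in
$\Omega_1$ for all $z$ in~$O_n[T^m]$. Writing $z=T^{*r}z'$, and using that
$\mathrm{Tr}=(T^*)^{\ell^{n-1}-1}$, we find:
$$
\mathrm{Tr}(z\alpha)=\mathrm{Tr}(z')\beta=\pm(T^{m-1}z)\beta.
$$
By~\eqref{graded}, the condition is $\ord\beta\geq-\ell(m-1)$. For
$\beta=x\,dq/q$ this means $\ord x\geq-\ell m$, by~(b).
\end{proof}

\section{The ideal class of the torsion}\label{sec5}
\para
Let $G_0(X)$ be the Grothendieck group of coherent sheaves on~$X$. Let
$\cl\colon G_0(X)\to\Cl(O)\otimes\FF_\ell$ be the Euler characteristic,
followed by the homomorphism on $K_0(O)$ that sends $O$ to zero and $O/\fa$
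to the class~$[\fa]$. Thus $\cl(\cW(\kappa))=-[\fa(\kappa)]$, and a sheaf
killed by $\fl$ has as image its Euler characteristic over $\FF_\ell$
times~$[\fl]$.

For an integer $a$, let $\langle a\rangle$ be its remainder
modulo~$\ell-1$, with $0\leq\langle a\rangle<\ell-1$, and put:
$$
F(a)=\frac{\langle a\rangle\,(\ell-1-\langle a\rangle)}{24}.
$$
The function $F$ is even, and
$F(a+1)-F(a)=(\ell-2)/24-\langle a\rangle/12$.

Fix~$\fl$, and put $a=a_\fl(\kappa)$. Let $\mathcal{G}_i$ be the quotient of
our sheaf with $i_\fl=i$ by that with $i_\fl=i+1$. It lives on~$C_\fl$; let
$D_i$ be its Euler characteristic. Multiplication by $\lambda$ is an
injection $\mathcal{G}_i\to\mathcal{G}_{i+1}$ that is bijective away from
the nodes. By Proposition~\ref{poles} and~\ref{igusa}(a), the largest order
of pole allowed in $\mathcal{G}_i$ at a node is
$k_i=\ell(i+1)-\langle i-a\rangle$. There are $s$ geometric nodes, so
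$$
D_{i+1}-D_i=s\cdot\frac{k_{i+1}-k_i}{\ell-1}=\frac{k_{i+1}-k_i}{12}.
$$
Modulo~$\ell$, the difference between $D_i$ and $F(i+1-a)-F(i-a)$ is
therefore independent of~$i$. As $e$ is divisible by $\ell$ and is $1$
modulo~$\ell-1$, we get for every $b\geq0$:
\begin{equation}\label{sum}
\sum_{0\leq i<be}D_i\equiv F(be-a)-F(-a)=F(a-b)-F(a)\pmod\ell.
\end{equation}

\begin{thm}\label{class}
Let $\ell>13$ be a prime that is $1$ modulo~$12$, let $n\geq3$, let $\kappa$
be an odd primitive character modulo~$\ell^n$, and let $\nu$ be a character
of~$\FF_\ell^*/\mu_{12}$. Then, in $\Cl(O)\otimes\FF_\ell$:
$$
[\fa(\kappa\nu)]-[\fa(\kappa)]=\sum_{\fl\mid\ell}
\bigl(F(a_\fl(\kappa\nu))-F(a_\fl(\kappa))\bigr)\,[\fl].
$$
\end{thm}
\begin{proof}
Take $\cH$ as in Proposition~\ref{twist}, with all $b_\fl\geq0$, and write
$\cW=\cW(\kappa)$. For any invertible sheaf~$\mathcal{N}$, the operator
$\mathcal{N}-1$ on $G_0(X)$ lowers the filtration by dimension of support.
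So any product of three such operators is zero. As $s$ is prime to~$\ell$,
the relation between $\cH^s$ and the $\cI_\fl$ gives, on
$G_0(X)\otimes\ZZ_{(\ell)}$:
$$
\cH=\prod_\fl\Bigl(1+t_\fl(\cI_\fl-1)+\tbinom{t_\fl}{2}(\cI_\fl-1)^2\Bigr),
\qquad t_\fl=\frac{b_\fl}{\ell-1}.
$$
By \eqref{sum} for multiples $b$ of $\ell-1$, tensoring $\cW$ with a
monomial in the $\cI_\fl$ does not change its image under~$\cl$. Hence
$\cl(\cW\otimes\cH)=\cl(\cW)=-[\fa(\kappa)]$.

On the other hand, $\cW\otimes\cH$ is the subsheaf $\cW(\kappa\nu,be)$
of~$\cW(\kappa\nu)$. Applying \eqref{sum} to~$\kappa\nu$, we find:
$$
\cl(\cW\otimes\cH)=-[\fa(\kappa\nu)]
-\sum_\fl\bigl(F(a_\fl(\kappa))-F(a_\fl(\kappa\nu))\bigr)[\fl].
$$
Comparing the two expressions gives the theorem.
\end{proof}

\section{Torsion at $\ell$ and companion forms}\label{sec6}
\para
Theorem~\ref{class} is of use to us only if the primes above $\ell$ do not
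themselves divide~$\fa(\kappa)$. For even $k$, let $S_k$ be $\eta^{12}$
times the space of modular forms of level one and weight $k-6$
over~$\FF_\ell$. For odd $a$ with $0<a<\ell-1$, we call $(A,B)$ in
$S_{a+1}\times S_{\ell-a}$ a \emph{companion pair of type~$a$} if
$$
c_m(A)=m^ac_m(B)\qquad\text{for all $m$ prime to $\ell$}.
$$
This notion does not involve~$n$.

\begin{prop}\label{companion}
If $\fl$ divides $\fa(\kappa)$, then there is a non-zero companion pair of
type $a=\langle a_\fl(\kappa)\rangle$.
\end{prop}
\begin{proof}
By~\eqref{divides}, $\cW(\kappa)/\fl\cW(\kappa)$ has a non-zero global
section. Let $A$ and $B'$ be the reductions of $g$ and $\Psi g$, for local
lifts $g$ of this section along $C_\fl$ and~$C'_\fl$. They are independent
of the lifts. They are not both zero, since otherwise every local lift would
be divisible by~$\lambda$. Their weights are $a+1$ and~$1-a$.

Let $P$ be a point of the fibre of $X_\mu$ at~$\fl$. A local lift at
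$\pi(P)$ is regular along this fibre and along all horizontal divisors
through~$P$, hence at~$P$. So $A$ is regular away from the supersingular
points. The operator $\Psi$ takes forms without poles above a point of $X_K$
to forms without poles above its image under the Atkin--Lehner involution.
So the same argument applies to~$B'$.

Now take a lift $g$ in~$\Lambda(\kappa,0)$. By Proposition~\ref{stable},
$\Psi Ug$ is in~$\Lambda(\kb,0)$. By~\eqref{psi}, its reduction is
$$
B=(Q\,d/dQ)^{\ell-1-a}A+(B')^\ell.
$$
The differential $dq/q$ has no zeros away from the supersingular points, so
$B$ too is regular there. As $A$ and $B$ are odd in~$Q$, the same holds for
$A/\eta^{12}$ and~$B/\eta^{12}$. At the supersingular points,
Proposition~\ref{poles} with $i=0$ shows that $A$ and $B$ have order at
least~$-\ell$. By~\ref{igusa}(a), their orders are then at least $-(a+1)$
and $-(\ell-a)$. This says that $A$ is in $S_{a+1}$ and $B$ is
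in~$S_{\ell-a}$. The formula for $B$ shows that $(A,B)$ is a companion pair,
and that it is not zero.
\end{proof}

\section{The prime $73$}\label{sec7}
\para
We now take $\ell=73$, and first exclude companion pairs of type $a$ prime
to~$72$. Interchanging $A$ and $B$ replaces $a$ by $72-a$, so we may assume
that $a<36$. On $S_{a+1}$ we define a bilinear form:
$$
G(A,A')=\text{the constant term of }\;
\Bigl(\sum_{m\leq11}m^{-a}c_m(A)Q^m\Bigr)\cdot A'/\Delta^6.
$$
If $(A,B)$ is a companion pair, then $G(A,A')$ is the constant term of
$BA'/\Delta^6$. This is a weakly holomorphic form of level one and weight
two, so its constant term is zero. Hence $A=0$ if $G$ is non-degenerate.
Then $B/\eta^{12}$ is $O(q^6)$ and has weight less than~$72$, so $B=0$ as
well.

For $a=1$ and $a=7$ the space $S_{a+1}$ is zero. For the other $a$ we use the
basis $\eta^{12}\Delta^iE_4^\alpha E_6^\beta$, with $\beta\leq1$ and
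$12i+4\alpha+6\beta=a-5$, ordered by increasing~$i$. Only six coefficients
of each series are needed. The matrices of $G$ modulo~$73$, with rows
indexed by the first argument, and their determinants are:
$$
\begin{array}{c|cccccccc}
a&5&11&13&19&17&23&25&31\\ \hline
G\rule{0pt}{3ex}&(50)&(31)&(70)&(25)&\mat{-3}{22}{18}{30}&\mat{-2}{20}{-8}{-8}&
\mat{35}{-15}{5}{30}&\mat{-2}{12}{0}{-28}\\[1ex]
\det&50&31&70&25&25&30&30&56
\end{array}
$$
$$
\begin{array}{c|cc}
a&29&35\\ \hline
G\rule{0pt}{4ex}&
\left(\begin{smallmatrix}-11&-16&22\\-6&2&3\\14&13&29\end{smallmatrix}\right)&
\left(\begin{smallmatrix}1&18&21\\-1&22&-6\\-26&23&-11\end{smallmatrix}\right)\\[2ex]
\det&62&19
\end{array}
$$
No determinant vanishes. With Proposition~\ref{companion} this gives the
following.

\begin{prop}\label{coprime}
If $\ell=73$ and $\kappa$ has order $72\cdot73^{n-1}$, then $\fa(\kappa)$ is
prime to~$73$.
\end{prop}

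\para
Next we construct a character of~$\Cl(O)$. Let $\chi$ be a character
modulo~$73$ of order~$72$. For each $a$ in $(\ZZ/72\ZZ)^*$ there is exactly
one prime $\fl_a$ above $73$ with $a_{\fl_a}(\chi)=a$. As $2$ has order $9$
modulo~$73$, the number $\theta=\chi(2)+\chi(2)^{-1}$ is a root of
$x^3-3x+1$, and generates $k=\QQ(\mu_9)^+$. This field has class number one,
and its unit group is generated by $-1$ and the conjugates of~$\theta$. For
$i$ in~$\ZZ/3\ZZ$, let $\iota_i\colon k\to\QQ_{73}$ be the embedding with
$\iota_i\theta\equiv2^{2^i}+2^{-2^i}$ modulo~$73$. It induces the prime
below $\fl_a$ when $a\equiv\pm2^i$ modulo~$9$.

Let $\varphi\colon\QQ_{73}^*\to\FF_{73}$ be the homomorphism with
$\varphi(73)=0$ and $\varphi(x)=(x^{72}-1)/73$ for units~$x$. Its values at
$2$, $3$, $5$, $7$ are $56$, $26$, $33$, $59$, and
$\varphi(x+73t)=\varphi(x)-t/x$ for a unit~$x$. From this one gets:
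$$
\begin{array}{c|ccc}
i&0&1&2\\ \hline
\iota_i\theta\bmod73^2&3470&2687&4501\\
\varphi(\iota_i\theta)&31&29&13\\
\varphi(\iota_i(5-2\theta))&2&55&16
\end{array}
$$
The element $5-2\theta$ has norm~$73$ and generates the prime below~$\fl_1$.
The first entry of the last row follows from the other two, because the row
has sum $\varphi(73)=0$. For $x$ in $k^*$ put:
$$
\delta_k(x)=\varphi(\iota_0x)+8\,\varphi(\iota_1x)+64\,\varphi(\iota_2x).
$$
As $8$ is a cube root of unity in~$\FF_{73}$, conjugating $x$ multiplies
$\delta_k(x)$ by a power of~$8$. The special property of $73$ that we use
is:
$$
\delta_k(\theta)=31+8\cdot29+64\cdot13=15\cdot73=0.
$$
So $\delta_k$ vanishes on units, and is a function on the ideals of~$k$. For
an ideal $\fa$ of $O_K$ we define
$\delta(\fa)=\delta_k(\mathrm{N}_{K/k}\fa)$.

\begin{prop}\label{delta}
The function $\delta$ induces a homomorphism $\Cl(O)\to\FF_{73}$. If $\fp$
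lies above a prime $p\neq73$ and $\delta(\fp)\neq0$, then $p^{72}\equiv1$
modulo~$73^{n-1}$. Moreover $\delta(\fl_a)=6\,\xi(a)$, where $\xi$ is the
character modulo $9$ with $\xi(\pm2^i)=8^i$.
\end{prop}
\begin{proof}
For $x$ in~$K^*$, each $\iota_i(\mathrm{N}_{K/k}x)$ is a norm from
$\QQ_{73}(\mu_{73^{n-1}})$. It therefore lies in
$73^\ZZ\times(1+73^{n-1}\ZZ_{73})$, on which $\varphi$ vanishes as $n\geq3$.
So $\delta$ kills principal ideals.

If $p^{72}\not\equiv1$ modulo~$73^{n-1}$, then the residue degree of $\fp$
over $k$ is divisible by~$73$. So $\mathrm{N}_{K/k}\fp$ is a $73$rd power,
and $\delta(\fp)=0$. This applies to $p=2$ and $p=3$, since $\varphi(2)$ and
$\varphi(3)$ are non-zero. Hence $\delta$ factors through~$\Cl(O)$.

Finally, $\delta(\fl_1)=2+8\cdot55+64\cdot16=6$. Passing to the prime induced
by $\iota_i$ shifts the last row of the table cyclically by $i$ places to
the right, and so multiplies this value by~$8^i$.
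\end{proof}

\begin{thm}\label{main}
For every $n\geq3$ there are a prime $p\geq7$ with $p^{72}\equiv1$
modulo~$73^{n-1}$, and a Katz cuspidal eigenform of weight one and level
$4\cdot73^n$ over~$\Fbar_p$, whose Galois representation is unramified
outside $\{2,73\}$, has conductor $4\cdot73^n$, and has projective image
$\PSL_2(\FF_{p^d})$ or $\PGL_2(\FF_{p^d})$ for some~$d$.

In particular, for infinitely many primes $p$, one of these groups is the
Galois group of an extension of $\QQ$ unramified outside~$\{2,73\}$.
\end{thm}
\begin{proof}
Let $\psi$ be a character modulo $73^n$ of order~$73^{n-1}$, and take
$\kappa=\chi\psi$ and $\nu=\chi^{24}$. Then $\kappa$ and $\kappa\nu$ are
odd and primitive, of order $72\cdot73^{n-1}$. Their exponents at $\fl_a$
are $a$ and~$25a$.

The sums of $a(72-a)$ over the $a$ with $0<a<36$ that are prime to~$72$ and
congruent to $\pm1$, $\pm2$, $\pm4$ modulo~$9$ are $3308$, $3548$, $3500$,
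respectively. So in~$\FF_{73}$:
$$
\sum_{a\in(\ZZ/72\ZZ)^*}\xi(a)F(a)
=\frac{3308+8\cdot3548+64\cdot3500}{12}=16.
$$
As $\xi(25)^{-1}=64$, Theorem~\ref{class} and Proposition~\ref{delta} give:
$$
\delta(\fa(\kappa\nu))-\delta(\fa(\kappa))
=6\sum_a\xi(a)\bigl(F(25a)-F(a)\bigr)=6\cdot63\cdot16\neq0.
$$
Hence $\fa(\kappa)$ or $\fa(\kappa\nu)$ has a prime factor $\fp$ with
$\delta(\fp)\neq0$. By Proposition~\ref{coprime}, its residue characteristic
$p$ is not~$73$. By Proposition~\ref{delta}, $p^{72}\equiv1$
modulo~$73^{n-1}$. In particular $\varphi(p)=0$, so $p\geq7$. Now
\eqref{divides} and Proposition~\ref{galois} give the eigenform. The last
statement follows because $p>73^{(n-1)/72}$.
\end{proof}

\begin{cor}
For infinitely many primes~$p$, the field $L=\QQ(\sqrt[3]2,\mu_{73^\infty})$
has an everywhere unramified Galois extension with group
$\PSL_2(\FF_{p^d})$ for some~$d$.
\end{cor}
\begin{proof}
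Take the compositum of $L$ with a field given by Theorem~\ref{main}. By the
description of inertia in Proposition~\ref{galois}, and Abhyankar's lemma
at~$2$, it is unramified over~$L$. Its group contains $\PSL_2(\FF_{p^d})$,
because the Galois closure of $L$ is solvable over~$\QQ$. If the original
group is $\PGL_2(\FF_{p^d})$, the corresponding quadratic field is ramified
only at~$73$. It is then $\QQ(\sqrt{73})$, which lies in~$L$.
\end{proof}

\end{document}
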